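\documentclass[a4paper]{llncs}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rk}{\operatorname{rank}}

\title{Random colored triangulations of 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\begin{document}
\maketitle

\begin{abstract}
We determine, up to a piece of sublinear size, the topology of a uniform
random colored triangulation of a closed orientable 3-manifold with $n$
tetrahedra. With high probability it is the connected sum of
$(1/6-o(1))n$ copies of $S^2\times S^1$ and of a manifold that can be
triangulated with $o(n)$ tetrahedra. It is hyperbolic with probability at most
$n^{-\gamma n}$, for some $\gamma>0$. We also show that the number of vertices
lies between $n^{1/3-o(1)}$ and $O(n^{8/9})$, which disproves the logarithmic
growth expected by Chapuy and Perarnau. The proof reduces the dual graphs to
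schemes whose size is linear in the degree minus three times the first Betti
number.
\end{abstract}

\section{Introduction}

\subsubsection{Context.}
A \emph{colored triangulation} is a gluing of $n=2k$ tetrahedra, with corners
colored $0,1,2,3$, that respects the colors and the orientations. Its dual is a
bipartite 4-regular graph $G$ with colored edges. When the glued space $M(G)$ is
a manifold, $G$ is called a \emph{gem} of size $k$. Every closed orientable
3-manifold arises in this way \cite{FGG,Lins}. This article asks which manifold
is obtained when the gem is chosen uniformly at random.

Dunfield and Thurston \cite{DT} showed that a random gluing of tetrahedra is
almost never a manifold, and studied random Heegaard splittings instead. These
are hyperbolic \cite{Maher}, and so are random gluings of truncated tetrahedra
\cite{PR}. To our knowledge, the topology of a gluing \emph{conditioned} to be a
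closed manifold has remained unknown. The closest result is due to Chapuy and
Perarnau \cite{CP}. They proved that the number of gems is $n^{n/6}$ up to
exponential factors, and deduced that a uniform one has $O(n/\log n)$ vertices
in its triangulation. They expected the true order to be $O(\log n)$.

\subsubsection{Our results.}
Let $\delta(G)$ be the degree of a gem in the sense of \cite{GS}, and let
$b_1(G)$ be the first rational Betti number of $M(G)$. We call
\[ \tau(G)=\delta(G)-3b_1(G) \]
the \emph{defect} of $G$. It is a non negative integer, and our first result is
that it controls everything in $M(G)$ except the handles. We write
$N\#h(S^2\times S^1)$ for a manifold obtained from $N$ by $h$ connected sums
with $S^2\times S^1$, shared among the components if $N$ is disconnected.

\begin{theorem}\label{thm:structure}
There is a constant $\varepsilon\in(0,1)$ with the following property. For every
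gem $G$ with $c$ connected components there are an integer $h\geq0$ and a gem
$G_0$ of size at most $c+\tau(G)/\varepsilon$ such that
\[ M(G)\cong M(G_0)\#h(S^2\times S^1)\;. \]
\end{theorem}

Graphs of large defect turn out to be rare, and this gives our main result. As
in \cite{CP}, random gems are labeled and need not be connected.

\begin{theorem}\label{thm:topology}
There are constants $C,\gamma>0$ such that, for $k$ large and $G$ a uniform gem
of size $k$:
\begin{itemize}
\item with probability at least $1-e^{-k}$ we have
$M(G)\cong N\#h(S^2\times S^1)$, where
\[ \frac k3-\frac{Ck}{\sqrt{\log k}}\leq h\leq\frac k3 \]
and $N$ has a colored triangulation with at most $Ck/\sqrt{\log k}$ tetrahedra;
\item the probability that $M(G)$ has no $S^2\times S^1$ summand, and in
particular that it is irreducible or hyperbolic, is at most $k^{-\gamma k}$.
\end{itemize}
The same holds for uniform connected gems.
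\end{theorem}

Finally, the number $V(G)$ of vertices of the triangulation grows polynomially.

\begin{theorem}\label{thm:vertices}
Let $\omega(k)\to\infty$. For a uniform gem of size $k$, with probability
tending to one,
\[ k^{1/3}/\omega(k)\leq V(G)\leq Ck^{8/9}\;. \]
Along a set of integers $k$ of density one, the lower bound can be replaced by
$k^{2/3}/\omega(k)$.
\end{theorem}

\subsubsection{Discussion.}
Theorem~\ref{thm:topology} implies that the first Betti number, the rank of the
fundamental group and the Heegaard genus of a random connected gem are all
$(1/6+o(1))n$, while its simplicial volume is $o(n)$. The uniform model is thus
very far from the hyperbolic models of \cite{Maher,PR}.

Our strategy comes from Gurau and Schaeffer \cite{GS}. They remove from a colored
graph the structures that can proliferate at fixed degree, follow the degree
through separating and non separating removals, and bound the remaining scheme
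by a count of short faces. Their result does not apply here, because a typical
gem has degree close to $k$. We replace the degree by the defect, for which
handles cost nothing, just as melons and chains cost nothing for the degree.

Several tools are also borrowed. The switches and the rigid gems of
Section~\ref{sec:schemes} are due to Lins \cite{Lins} (see also \cite{BG}). The
description of a gem by two planar graphs is that of \cite{CP}. That local
gluings have only exponential entropy is the idea behind locally constructible
spheres \cite{DJ,BZ}. The two new ingredients are a linear lower bound on the
defect of rigid gems (Proposition~\ref{prop:rigid}) and a bound on the number of
gems with a given Betti number (Proposition~\ref{prop:count}).

We do not determine the manifold $N$, nor the exact exponent of $V(G)$. The
corresponding questions for uncolored gluings are not treated here.

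\subsubsection{Organization of the paper.}
Section~\ref{sec:notation} introduces gems and expresses the defect as a sum of
ranks. Section~\ref{sec:schemes} defines schemes and proves
Theorem~\ref{thm:structure}, up to a proposition established in
Section~\ref{sec:rigid}. Section~\ref{sec:enum} contains the enumerative bounds,
from which Section~\ref{sec:dominant} derives Theorem~\ref{thm:topology}.
Theorem~\ref{thm:vertices} is proved in Section~\ref{sec:vertices}.

\section{Notation and generalities on colored graphs}\label{sec:notation}

The letter $C$ denotes an absolute constant whose value may change from line to
line.

\begin{definition}
A \emph{colored graph} of size $k$ consists of $k$ labeled black vertices, $k$
labeled white vertices, and four perfect matchings between them, of colors
$0,1,2,3$. A \emph{face} is a connected component of the subgraph formed by two
colors. A \emph{bubble} is a connected component of the subgraph formed by three
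colors.
\end{definition}

We write $F$, $V$ and $c$ for the numbers of faces, bubbles and connected
components of $G$, and $|x|$ for the length of a face $x$.

The space $M(G)$ has one tetrahedron for each vertex of $G$. An edge of color
$i$ glues the two triangles opposite to the corners of color $i$. Faces of $G$
correspond to edges of the triangulation, and bubbles to its vertices. Filling
in the faces of a bubble gives a closed surface, the link of the corresponding
vertex. Hence $G$ is a gem if and only if all these surfaces are spheres, that
is, every bubble with $2j$ vertices has $j+2$ faces \cite{FGG}.

Each face lies in two bubbles, so a gem satisfies
\begin{equation}\label{eq:F}
F=2k+V\;.
\end{equation}
The \emph{degree} of \cite{GS}, summed over the components, is
\begin{equation}\label{eq:delta}
\delta=3k+3c-F=k+3c-V\leq k-c\;,
\end{equation}
where we used $V\geq4c$.

The colors can be split into two pairs in three ways. For the splitting
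$\pi=01|23$, let $\Gamma_\pi$ be the part of the 1-skeleton of the triangulation
spanned by the vertices of colors $2$ and $3$. Its nodes are the $012$-bubbles
and the $013$-bubbles, and its edges are the $01$-faces. Let $g_\pi$ be its
cycle rank. Define a matrix $A_\pi$, with rows indexed by the $01$-faces $x$ and
columns by the $23$-faces $f$, by
\[ A_\pi(x,f)=\#\{\text{black vertices of }x\cap f\}
             -\#\{\text{white vertices of }x\cap f\}\;. \]
The other two splittings are treated in the same way.

\begin{lemma}\label{lem:rank}
For every gem, $\sum_\pi g_\pi=\delta$, and $b_1=g_\pi-\rk A_\pi$ for each $\pi$.
Consequently
\[ \tau=\sum_\pi\rk A_\pi\geq0\qquad\text{and}\qquad b_1\leq k/3\;. \]
\end{lemma}
\begin{proof}
Let $\Gamma'_\pi$ be the graph spanned by the vertices of the two other colors.
In each component of $M(G)$, the graphs $\Gamma_\pi$ and $\Gamma'_\pi$ are the
spines of the two handlebodies of a Heegaard splitting \cite{FGG}. They
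therefore have the same cycle rank. Summing the cycle ranks of the six graphs
gives $2\sum_\pi g_\pi=F-3V+6c$, which equals $2\delta$ by \eqref{eq:F}.

The first homology of $M(G)$ is the cycle space of $\Gamma_\pi$ modulo the links
of the edges of $\Gamma'_\pi$. The link of the edge corresponding to $f$ runs
through the $01$-face of each vertex of $f$, in one direction for black vertices
and in the other for white ones. Up to sign it is the column $f$ of $A_\pi$.
\qed
\end{proof}

The gem of size one is denoted by $\Theta$, and $M(\Theta)=S^3$. To \emph{insert
a melon} in an edge of color $i$ is to subdivide it by two new vertices and to
replace the middle segment by three parallel edges of the other colors. This
operation preserves the manifold and creates exactly one bubble.

\section{Schemes}\label{sec:schemes}

\subsection{Switches}

Let $e=bw$ and $e'=b'w'$ be distinct edges of the same color, with $b,b'$ black.
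To \emph{switch} them is to replace them by $bw'$ and $b'w$. Each of the two
edges lies in three faces. A face containing both is split in two by the switch,
while two distinct faces of the same colors, one through each edge, are merged.

If $e$ and $e'$ have no bubble in common, the switch replaces three pairs of
spheres by their connected sums, so the result is a gem. The reduction uses the
opposite situation.

\begin{lemma}[\cite{Lins,BG}]\label{lem:switch}
Let $G'$ be obtained from a gem $G$ by switching two edges that share
$j\in\{2,3\}$ faces. Then $G'$ is a gem, and:
\begin{itemize}
\item if $j=2$, then $M(G')\cong M(G)$ and $\tau(G')=\tau(G)-1$;
\item if $j=3$, then $M(G')$ is obtained by cutting $M(G)$ along a sphere and
capping with two balls, and $\tau(G')=\tau(G)$.
\end{itemize}
\end{lemma}
\begin{proof}
The two edges correspond to triangles with the same three vertices and with $j$
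sides in common. Their union is an embedded disc if $j=2$, and an embedded
sphere if $j=3$. Turning around a common side, we see that the tetrahedra $b$
and $w'$ lie on one side of this surface, and $b'$ and $w$ on the other. Cut
$M(G)$ along the surface. Recall that folding a boundary sphere shut along a
circle gives the same manifold as capping it with a ball.

If $j=2$, the cut creates one boundary sphere made of four triangles. The
gluings prescribed by $G$ and by $G'$ fold it along two different circles, so
the manifolds are homeomorphic. The number of faces increases by one, so the
degree decreases by one.

If $j=3$, the cut creates two boundary spheres, and $G'$ folds each of them
shut. The number of faces increases by three. If the sphere is separating, $c$
increases by one while $\delta$ and $b_1$ are unchanged. Otherwise a summand
$S^2\times S^1$ is removed, $\delta$ decreases by three and $b_1$ by one.
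\qed
\end{proof}

In particular, switching two edges in different components produces the
connected sum of the two manifolds, oriented by the bipartition.

\subsection{Schemes of fixed defect}

\begin{definition}
A connected gem is \emph{rigid} if no two edges of the same color share two
faces.
\end{definition}

Starting from a gem $G$, apply the switches of Lemma~\ref{lem:switch} as long as
possible. Each of them increases the number of faces, which is at most $6k$, so
the process stops. All components of the final graph are rigid. Those different
from $\Theta$ form a \emph{scheme} of $G$. The scheme may depend on the choices
made, but its size is always controlled by the following result.

\begin{proposition}\label{prop:rigid}
There is $\varepsilon\in(0,1)$ such that every rigid gem of size $k\geq2$ has
defect at least $\varepsilon k$.
\end{proposition}
\begin{proof}
See Section~\ref{sec:rigid}. \qed
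\end{proof}

The defect is additive over components and does not increase during the
reduction. A scheme of $G$ therefore has size at most $\tau(G)/\varepsilon$. In
particular, only finitely many schemes occur at fixed defect.

\begin{proof}[of Theorem~\ref{thm:structure}]
By Lemma~\ref{lem:switch}, each component of $M(G)$ is the oriented connected
sum of the manifolds of the final components that come from it, and of copies of
$S^2\times S^1$. For each component of $G$, join the corresponding components of
the scheme by switches, or take $\Theta$ if there are none. The disjoint union
$G_0$ of these $c$ gems has size at most $c+\tau(G)/\varepsilon$.
\qed
\end{proof}

\section{Proof of Proposition~\ref{prop:rigid}}\label{sec:rigid}

Let $K$ be a rigid gem of size $k\geq2$. Let $s_i$ be the involution sending a
vertex to its neighbor along the edge of color $i$.

\subsubsection{Double edges and chords.}
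The graph $K$ has no face of length two. Indeed, suppose that $u$ and $w$ are
joined by edges of colors $i$ and $j$. Since $K\neq\Theta$, the edges of some
color $\ell$ at $u$ and $w$ are distinct. They share an $i\ell$-face and a
$j\ell$-face, contrary to rigidity.

Next, if $i,j,\ell$ are distinct, no edge of color $i$ has both ends on the same
$j\ell$-face. Otherwise the edges of color $j$ at its two ends, which are
distinct, would share this face and an $ij$-face.

Consider a \emph{pair} $(v,\pi)$ made of a vertex and a splitting, and let $x$
and $f$ be the two faces through $v$ with the colors given by $\pi$. By the
previous paragraph, two vertices of $x\cap f$ are adjacent neither on $x$ nor on
$f$. This has two consequences.
\begin{itemize}
\item If $|x|=4$ or $|f|=4$, the vertices of $x\cap f$ are all black or all
white. Hence $A_\pi(x,f)\neq0$.
\item If $|x|=|f|=6$ and $A_\pi(x,f)=0$, then $x\cap f$ contains a vertex in the
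class of the bipartition opposite to $v$. It must be antipodal to $v$ on both
hexagons. For $\pi=01|23$ this reads $s_0s_1s_0v=s_2s_3s_2v$.
\end{itemize}
In the second case we call the pair \emph{flat}. We call a pair \emph{active} if
$|x|,|f|\leq12$ and $A_\pi(x,f)\neq0$. The remaining pairs are called
\emph{sparse}. Let $n_{\rm act}$ and $n_{\rm sp}$ be the numbers of active and
sparse pairs.

\subsubsection{There are few sparse pairs.}
Give each pair the weight $1/|x|+1/|f|-1/3$. By \eqref{eq:F}, the total weight
is $F-2k=V>0$. A flat pair has weight $0$, and an active pair has weight at most
$1/6$.

For a sparse pair, either one length is $4$ and the other is at least $14$, or
both lengths are at least $6$ and one is at least $8$. Its weight is thus at
most $1/4+1/14-1/3=-1/84$. It follows that
\begin{equation}\label{eq:sparse}
n_{\rm sp}\leq14\,n_{\rm act}\;.
\end{equation}

\subsubsection{There is no large flat region.}
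Let $W$ be the group generated by four involutions $s_0,\dots,s_3$ subject to
\[ (s_is_j)^3=1\;,\qquad s_0s_1s_0=s_2s_3s_2\;,\qquad s_0s_2s_0=s_1s_3s_1\;. \]
Put $\rho=s_1s_2$. The last two relations, together with $s_is_js_i=s_js_is_j$,
give
\[ s_3=s_2(s_1s_0s_1)s_2=\rho^{-1}s_0\rho\;,\qquad
   s_3=s_1(s_2s_0s_2)s_1=\rho s_0\rho^{-1}\;. \]
So $s_0$ commutes with $\rho^2$. As $\rho^3=1$ it commutes with $\rho$, and
therefore $s_3=s_0$ in $W$.

In the free product of the four involutions, $s_0s_3$ is thus a finite product
of conjugates of the relators and their inverses. Let $R$ bound the lengths of
the conjugating words. It is an absolute constant.

Every relator fixes a vertex of $K$ whose three pairs are flat. If all vertices
within distance $R$ of $v$ had this property, we would get $s_0v=s_3v$, that is,
a face of length two. Hence every vertex is within distance $R$ of a vertex with
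an active or a sparse pair. With \eqref{eq:sparse} we obtain
\begin{equation}\label{eq:active}
2k\leq4^{R+1}(n_{\rm act}+n_{\rm sp})\leq15\cdot4^{R+1}n_{\rm act}\;.
\end{equation}

\subsubsection{Active pairs force a large rank.}
Restrict $A_\pi$ to the faces of length at most $12$. Each column of this
submatrix has at most $12$ non zero entries, and every non zero row meets the
support of a column of any given column basis. So there are at most
$12\rk A_\pi$ non zero rows. Each of them accounts for at most $12$ active
pairs.

By Lemma~\ref{lem:rank}, $n_{\rm act}\leq144\,\tau(K)$. Together with
\eqref{eq:active}, this proves Proposition~\ref{prop:rigid}. \qed

\section{Enumeration}\label{sec:enum}

Let $\cG_k$ be the set of gems of size $k$, let $a_k=|\cG_k|/(k!)^2$, and let
$\PP_k$ be the uniform law on $\cG_k$. When $j$ black and $j$ white vertices are
added to a gem of size $k$, their labels can be chosen in $((k+j)!/k!)^2$ ways.
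This factor is absorbed by the normalization of $a_k$.

\subsection{Melons and handles}

\begin{lemma}\label{lem:ratio}
For all $k\geq1$ we have $a_{k+1}\geq a_k/2$ and $a_{k+3}\geq ka_k/4$. The same
inequalities hold for connected gems.
\end{lemma}
\begin{proof}
A melon can be inserted in any of the $k$ edges of color $0$. The operation can
be undone once its black vertex is known. Thus $(k+1)a_{k+1}\geq ka_k$.

For the second inequality, insert a melon in an edge of color $0$, a second
melon in the edge of color $1$ of the first, and a third in the edge of color
$2$ of the second. Let $e$ be the edge of color $3$ of the third melon. The
three bubbles containing $e$ consist of new vertices only. Switching $e$ with
any of the $k$ old edges of color $3$ therefore gives a gem, which is connected
if the original one is.

Given the black vertex of the first melon, the five other new vertices are found
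by following prescribed colors, and the construction can be undone. Thus
$(k+3)a_{k+3}\geq k^2a_k$.
\qed
\end{proof}

Since $a_1=1$, we recover the lower bound of \cite{CP}, for all gems and for
connected ones:
\begin{equation}\label{eq:lower}
a_k\geq C^{-k}k^{k/3}\;.
\end{equation}
The lemma also gives, for $k\geq8$ and $j\leq k/2$,
\begin{equation}\label{eq:down}
a_{k-j}\leq4(8/k)^{\lfloor j/3\rfloor}a_k\leq4k\,(8/k)^{j/3}a_k\;.
\end{equation}

\subsection{Gems with a given Betti number}

Set $\sigma(G)=k-3b_1(G)$. By \eqref{eq:delta},
\begin{equation}\label{eq:sigma}
\sigma=\tau+V-3c\geq\tau+V/4\geq\tau+c\;.
\end{equation}

\begin{proposition}\label{prop:count}
For every $y\geq0$, the number of isomorphism classes of gems of size $k$ with
$\sigma\geq y$ is at most
\[ C^k\,k^{\frac k3-\frac{y^2}{72k}}\;. \]
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:rank}, some splitting satisfies $g_\pi\leq k/3$. At the cost of
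a factor $3$ we may assume that it is $01|23$. We drop the index $\pi$ and put
$r=\rk A=g-b_1$.

The gem is obtained from the disjoint union of its $012$-bubbles and
$013$-bubbles by gluing together the two copies of each $01$-face. We show that
many of these gluings are forced by the others.

\emph{Choice of the forced faces.}
A non zero $r\times r$ minor of $A$ provides distinct $01$-faces
$x_1,\dots,x_r$ and distinct $23$-faces $f_1,\dots,f_r$ with $A(x_i,f_i)\neq0$.
Select each $x_i$ independently with probability $p=r/(4k)$. Let $X$ be the set
of selected $x_i$ such that $f_i$ meets no other selected face. Since
$\sum_i|f_i|\leq2k$, the expectation of $|X|$ is at least
\[ \sum_ip\,(1-p|f_i|)\geq pr-2kp^2=\frac{r^2}{8k}\;. \]
Fix a choice with $|X|\geq r^2/(8k)$.

Let $x_i\in X$, and list the vertices of $x_i\cap f_i$ in cyclic order along
$f_i$. As $A(x_i,f_i)\neq0$, two consecutive ones (equal, if there is only one)
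are both black or both white. The arc of $f_i$ between them has even length, so
its end edges have colors $3$ and $2$. No interior vertex of this arc lies on a
face of $X$.

Once all the faces outside $X$ are glued, the arc is therefore a path from the
$013$-copy of $x_i$ to its $012$-copy. In particular, deleting $X$ from $\Gamma$
disconnects no component. Choose a spanning forest $T$ of $\Gamma$ that avoids
$X$. Exactly $g-|X|$ edges of $\Gamma$ lie outside $T\cup X$.

\emph{The code.}
Choose a base vertex on each $01$-face. Mark it in both copies, with a mark
telling whether the face is in $T$, in $X$, or in neither. The gluing of two
copies is determined by their base vertices. For each face of $X$, mark also the
end of its arc on the $013$-copy. The code has two parts.
\begin{enumerate}
\item The list of the marked bubbles, in depth first order along $T$. The first
bubble of each tree is flagged and rooted arbitrarily. Every other bubble is
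rooted at the base vertex of the face leading to its parent. Children are
ordered by a fixed exploration of their rooted parent.
\item The matching between the two copies of the faces outside $T\cup X$.
\end{enumerate}
Rooted planar maps are exponentially many \cite{Tutte}, and the listed bubbles
have $4k$ vertices in total. So the first part takes at most $C^k$ values. The
second takes at most $(g-|X|)!\leq k^{g-|X|}$ values.

\emph{Decoding.}
The first part determines the gluings along $T$, and the second all the other
gluings outside $X$. For a face of $X$, start from the marked end of its arc and
follow the colors $3,2,3,\dots$ until an unglued face is reached. That face is
the other copy. Hence the code determines the gem up to isomorphism.

Finally, $t\mapsto t-(t-b_1)^2/(8k)$ is increasing on $[b_1,k/3]$, so
\[ g-|X|\leq g-\frac{(g-b_1)^2}{8k}\leq\frac k3-\frac{(k/3-b_1)^2}{8k}
   =\frac k3-\frac{\sigma^2}{72k}\;. \]
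This completes the proof. \qed
\end{proof}

An isomorphism class contains at most $(k!)^2$ labeled gems. Taking $y=0$ we
recover the upper bound of \cite{CP}:
\begin{equation}\label{eq:upper}
a_k\leq C^kk^{k/3}\;.
\end{equation}

\section{Dominant manifolds}\label{sec:dominant}

We now prove Theorem~\ref{thm:topology}. Dividing the bound of
Proposition~\ref{prop:count} by \eqref{eq:lower} gives
\begin{equation}\label{eq:tail}
\PP_k(\sigma\geq y)\leq C^k\,k^{-y^2/(72k)}\;,
\end{equation}
and the same bound for uniform connected gems.

Write $M(G)\cong M(G_0)\#h(S^2\times S^1)$ as in Theorem~\ref{thm:structure}. By
\eqref{eq:sigma}, the size of $G_0$ is at most $\sigma/\varepsilon$. By
Lemma~\ref{lem:rank}, $b_1(G_0)\leq\sigma/(3\varepsilon)$. Since
$h=b_1(G)-b_1(G_0)$, we get
\[ \frac k3\geq h\geq\frac{k-\sigma}3-\frac{\sigma}{3\varepsilon}
   \geq\frac k3-\frac\sigma\varepsilon\;. \]
For $y=C'k/\sqrt{\log k}$ with $C'$ large, the right hand side of
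\eqref{eq:tail} is at most $e^{-k}$. This proves the first assertion.

If $M(G)$ has no $S^2\times S^1$ summand, then $h=0$ and
$\sigma\geq\varepsilon k/3$. By \eqref{eq:tail} this has probability at most
$C^kk^{-\varepsilon^2k/648}$, which proves the second assertion. \qed

\section{The number of vertices}\label{sec:vertices}

The three subsections below prove the three bounds of
Theorem~\ref{thm:vertices}.

\subsection{The upper bound}

We first bound the number of components. If $c\geq2j$, the $j$ smallest
components have size at most $k/j$ each, and at most $k/2$ in total. Removing
them and using \eqref{eq:down} and \eqref{eq:upper} gives
\[ \PP_k(c\geq2j)\leq4k\Bigl(\sum_{1\leq i\leq k/j}(Ci/k)^{i/3}\Bigr)^j
   \leq4k\Bigl(\sum_{i\geq1}(C/j)^{i/3}\Bigr)^j\;. \]
For $j=\lceil\log k\rceil$ this tends to zero.

Suppose now that $G$ has at least $c+j$ bubbles of colors $123$, with
$j\leq k/2$. Choose $j$ edges of color $0$ that form a forest on these bubbles.
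For each of them in turn, delete its two ends and join the loose edges of equal
color. These are cancellations of 1-dipoles, which preserve the manifold
\cite{FG}. The result is a gem $G'$ of size $k-j$.

The $123$-bubbles of $G'$ are connected sums of those of $G$. The necks of these
sums are $j$ disjoint closed curves, each crossing one edge of each of the
colors $1,2,3$. The curves determine $G$, up to the labels of the deleted
vertices. To recover it, cut the edges at the three crossing points of each
curve and reinsert the two vertices.

To describe the curves, we first give the number of crossing points on each
edge, in at most $\binom{3k+3j}{3j}$ ways. Inside each face the curves then form
a non crossing matching of these points. All these matchings are described by a
parenthesis word of length $6j$. By \eqref{eq:down}, the probability of having
$c+j$ such bubbles is at most
\[ (Ck/j)^{3j}\,\frac{a_{k-j}}{a_k}\leq4k\,\bigl(Ck^{8/3}/j^3\bigr)^j\;. \]
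This tends to zero for $j=\lceil C'k^{8/9}\rceil$ with $C'$ large. The same holds
for the three other kinds of bubbles, so $V\leq4(c+j)=O(k^{8/9})$ with
probability tending to one. \qed

\subsection{The lower bound for most sizes}

We may assume that $\omega(k)\leq\log k$. Take a gem with $V\leq v$ and insert
three melons successively in edges of color $0$. There are at least $k^3$ ways
to do so. Each melon is a bubble, so the result comes from at most $(v+3)^3$
choices. Therefore
\begin{equation}\label{eq:three}
\PP_k(V\leq v)\leq\frac{(v+3)^3}{k^3}\,\frac{a_{k+3}}{a_k}\;.
\end{equation}

Put $u_k=\log\bigl(4a_{k+3}/(ka_k)\bigr)$. By Lemma~\ref{lem:ratio}, $u_k\geq0$.
The sum of the $u_k$ telescopes, and \eqref{eq:upper} gives
\[ \sum_{k\leq m}u_k=m\log4+\log\frac{a_{m+1}a_{m+2}a_{m+3}}{a_1a_2a_3\,m!}\leq Cm\;. \]
Hence $u_k\leq\log\omega(k)$ outside a set of density zero. For these $k$, and
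$v=k^{2/3}/\omega(k)$, the right hand side of \eqref{eq:three} is
$O(\omega(k)^{-2})$. \qed

\subsection{The lower bound for all sizes}

For an arbitrary $k$ we need a way to make room for the melons. It is provided
by the faces of length two.

\begin{lemma}\label{lem:digons}
A gem of size $k$ has at least $k/9-2\tau/\varepsilon$ faces of length two.
\end{lemma}
\begin{proof}
The reduction of Section~\ref{sec:schemes} uses at most $k$ switches along
separating spheres, at most $b_1\leq k/3$ along non separating spheres, and at
most $\tau$ others. So at most $8k/3+2\tau$ edges of the final graph are not
edges of $G$.

The final graph has at least $k-\tau/\varepsilon$ components $\Theta$. At most
$8k/9+2\tau/3$ of them contain three or more new edges. Each of the others
contains two parallel edges of $G$.
\qed
\end{proof}

Consider a face of length two, say of colors $01$, which is not part of a triple
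edge. To \emph{weld} it is to delete its two vertices, join the two loose edges
of color $2$, and join those of color $3$. This amounts to switching its two
incident edges of color $2$, which share at least two faces, and then removing a
melon. The result is thus a gem, and it has at most two more bubbles. The
operation can be undone once the two \emph{welded edges} are known.

A \emph{site} is a sequence of one or two faces of length two that can be welded
in turn so that, in the resulting gem, some bubble with at most $800$ vertices
contains one welded edge of each. An edge merged by the second welding is
identified with the edge it becomes.

\begin{lemma}\label{lem:sites}
There is $\eta>0$ such that every gem with $\tau+V\leq\eta k$ has at least
$\eta k$ sites.
\end{lemma}
\begin{proof}
At most $V$ faces of length two with given colors are part of triple edges. By
Lemma~\ref{lem:digons}, for $\eta$ small and after permuting the colors, there
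is a set $S$ of at least $k/60$ weldable $01$-faces of length two.

Draw the $023$-bubbles on their spheres. For $x\in S$ with vertices $u$ and $w$,
draw an arc from the center of the $23$-face of $u$ to $u$, then along the edge
of color $0$ to $w$, then to the center of the $23$-face of $w$. The two edges
of color $2$ at $u$ and $w$ lie on one side of this arc, and the two edges of
color $3$ on the other.

The arcs form an embedded graph. Its oriented incidence matrix consists of the
rows of $A_{01|23}$ indexed by $S$, so it has rank at most $\tau$. By Euler's
formula, the arcs cut the spheres into at least $|S|-\tau$ regions.

The arcs have $2|S|$ sides in total, so at most $2|S|/3$ regions are bordered by
three sides or more. A region bordered by no side, or only by the two sides of
one arc, covers a whole sphere, and there are at most $V$ of these. This leaves
at least $|S|/3-\tau-V\geq k/200$ regions bordered by one side, or by two sides
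of distinct arcs. At least $k/400$ of them contain at most $800$ vertices. Let
$P$ be such a region.

Suppose that $P$ is bordered by two arcs, and that welding one of the two faces
turns the other into a triple edge. This triple edge is a bubble containing a
welded edge, so the first face alone is a site. This case includes the one where
$P$ contains no vertex.

Otherwise, weld the faces bordering $P$, and draw each welded edge along the
corresponding side of its arc. The edges of colors $0,2,3$ in $P$ then form a
union of bubbles. This union is connected, because $P$ is tiled by faces and
sectors of $23$-faces, each of which meets it in a connected set. So the
bordering faces form a site.

Each arc borders at most two regions, so we obtain at least $k/800$ distinct
sites.
\qed
\end{proof}

Let $v\leq k^{1/3}$. For $i=1,2$, let $\mathcal B_i$ be the set of gems in
$\cG_k$ with $V\leq v$ and with at least $\eta k/2$ sites of length $i$.

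Given a gem in $\mathcal B_i$, weld a site. Then insert $i$ melons in edges of
color $0$, reusing the labels of the deleted vertices. There are at least
$(\eta k/2)(k/2)^i$ ways to do this. The result is a gem of $\cG_k$ with at most
$v+6$ bubbles.

To undo the construction, we choose the $i$ melons and the small bubble, in at
most $(v+6)^{i+1}$ ways. For each welded face we then choose one welded edge in
or next to the small bubble, in $O(1)$ ways, and the other one in at most $4k$
ways. Therefore
\[ \PP_k(\mathcal B_i)\leq C(v+6)^{i+1}/k\;. \]

By \eqref{eq:sigma} and \eqref{eq:tail}, the hypothesis of Lemma~\ref{lem:sites}
fails with probability at most $e^{-k}$ when $k$ is large. We conclude that
\[ \PP_k(V\leq v)\leq C(v+6)^3/k+e^{-k}\;. \]
This tends to zero for $v=k^{1/3}/\omega(k)$, which completes the proof of
Theorem~\ref{thm:vertices}. \qed

\end{document}
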